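# Adaptive Inference in Multivariate Nonparametric Regression Models Under First-Order Shape Restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study confidence intervals (CIs) for the value of a regression function that satisfies a system of inequalities $v(x,f)\cdot\nabla f\ge\beta(x,f)$. Such systems include monotonicity, one-sided bounds on elasticities and the Slutsky inequality. We find the minimax rate of adaptation between Hölder classes whenever the directions $v$ point into a common half-space. The rate is $n^{-1/(2+Q)}$, where $Q$ is computed from the Lie brackets of the restriction. An honest CI can shrink at a polynomial rate without any smoothness bound if and only if these brackets span the whole space. This can happen with a single inequality in any dimension, and the Slutsky inequality alone gives the rate $n^{-1/5}$ at Lipschitz demand functions. One CI, valid in finite samples, attains the rate for all Hölder exponents and constants, with no logarithmic loss. We also treat demand for $k$ goods with unrestricted heterogeneity. There, the weak axiom of revealed preference yields finite-sample CIs for average demand that shrink as fast as if the smoothness were known.

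## 1. Introduction

Suppose that we observe
$$y_i=f(x_i)+u_i,\qquad x_i\in\mathbb R^k,\quad u_i\sim N(0,1),\quad i=1,\dots,n,$$
and want a CI for $f(x_0)$. If coverage is required over a Hölder class, the CI cannot become shorter at smoother functions (Low, 1997). Its length is then dictated by a smoothness bound that the data cannot confirm. Shape restrictions offer a way out, and it is natural to ask which restrictions help, and by how much.

Kwon and Kwon (2020) answer this question for monotonicity along a fixed cone of directions. Suppose the cone spans $k_+$ dimensions. If coverage is required at Hölder exponent $\gamma_2$, the best length at exponent $\gamma_1\ge\gamma_2$ is of order $n^{-1/(2+k_+/\gamma_1+(k-k_+)/\gamma_2)}$. In particular, the smoothness bound can be dropped only if there are as many monotone directions as covariates.

The restrictions supplied by economic theory often have directions that are not fixed. The leading example is the Slutsky inequality $\partial_pf+f\,\partial_mf\le0$ for demand as a function of price and income. It imposes monotonicity in one direction out of two, and this direction depends on the unknown $f$. The resulting parameter space is not convex, so the theory based on moduli of continuity does not apply.

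In this paper, we treat general systems of the form
$$v(x,f(x))\cdot\nabla f(x)\ \ge\ \beta(x,f(x)).\tag{1.1}$$
To each inequality we attach the vector field $v\cdot\partial_x+\beta\,\partial_t$ on $\mathbb R^{k+1}$, with weight $1/\gamma_1$. We give the vertical field $\partial_t$ weight one, and let weights add under Lie brackets. Let $w_1\le\dots\le w_k\le\infty$ be the weights at which the brackets produce the $k$ dimensions other than the vertical one. We show that the minimax rate of adaptation is
$$n^{-1/(2+Q)},\qquad Q=\sum_{i=1}^k\min\{w_i,\,1/\gamma_2\}.\tag{1.2}$$
The formula remains true with $1/\gamma_2=\infty$, when coverage is required without any smoothness. For a fixed cone, all brackets vanish and (1.2) is the rate of Kwon and Kwon (2020). In general, the number of monotone directions does not decide whether a smoothness bound is needed. What decides it is the bracket condition of Hörmander (1967).

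The Slutsky inequality shows the mechanism. If $f(x_0)\ge t$, then for every $s<t$ we have $f\ge s$ along the ray from $x_0$ in the direction $-(1,s)$. Each ray contains no data, but the rays with $t-b\le s<t$ fill a sector. Within distance $H$ of $x_0$, this sector has area of order $H^2b$. Its average response has standard error of order $b$ when $nH^2b^3\asymp1$. A Lipschitz function allows $H\asymp b$, which gives $b\asymp n^{-1/5}$.

Our second result concerns demand for any number of goods when every household has its own preferences. Mean demand then need not satisfy the Slutsky inequality. We nevertheless construct a CI for mean demand, and for every other moment, that has finite-sample coverage whenever the households obey the weak axiom. It attains the rate $n^{-1/(2+k/\gamma)}$ for every exponent $\gamma\le1$, which could not be improved even if $\gamma$ were known. Its length, averaged over budgets, is $O(n^{-1/(2+k)})$ for every population, however irregular.

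Our results concern rates over parameter spaces. We do not optimize constants, and we do not study adaptation to each function.

**Related literature.** Cai and Low (2004) and Armstrong and Kolesár (2018) develop the theory of adaptive CIs for convex parameter spaces. Adaptive inference under univariate monotonicity is studied by Dümbgen (2003), Cai, Low and Xia (2013) and Armstrong (2015). Datta, Mukherjee and Sen (2026) construct honest bands under monotonicity in all coordinates or convexity. The closest paper is Kwon and Kwon (2020), who also obtain the limiting constants of the moduli for fixed cones. We borrow their device of forming a least favorable function as a maximum with an envelope. Our choice of scale follows the idea of Cai, Low and Xia (2013) of comparing an estimated length with its noise level.

Blundell, Horowitz and Parey (2012, 2017) and Horowitz and Lee (2017) impose the Slutsky inequality in nonparametric estimation and inference, together with smoothness conditions. Blundell, Browning and Crawford (2008) and Blundell, Kristensen and Matzkin (2014) bound demand by revealed preference. For heterogeneous populations, Hoderlein and Stoye (2014) compare choice probabilities across two budgets, as we do, and Kitamura and Stoye (2019) bound counterfactual demand from finitely many budgets. Dette, Hoderlein and Neumeyer (2016), Hausman and Newey (2016) and Maes and Malhotra (2024) derive restrictions on quantiles and moments of differentiable demands. We know of no earlier rate for honest pointwise inference under these restrictions alone.

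Our volume estimates are versions of the ball-box theorem of Nagel, Stein and Wainger (1985) and the accessibility theorem of Krener (1974). The upper estimate uses privileged coordinates, as in Bellaïche (1996). We prove the versions we need, which involve real weights and one-sided flows.

**Outline.** Section 2 defines the parameter spaces. Section 3 gives two general tools for adaptive CIs. Section 4 states the main theorem and proves its lower bounds, and Section 5 constructs the CI. Section 6 treats heterogeneous demand. The remaining proofs are in the supplement, whose sections carry the prefix S.

## 2. Nonparametric Regression Under First-Order Shape Restrictions

Let $\mathcal D\subset\mathbb R^k$ be a compact box with $x_0$ in its interior. The design points are i.i.d. on $\mathcal D$ with a density $p_X$ satisfying $0<\underline p\le p_X\le\bar p<\infty$. The errors are independent of each other and of the design. A compact interval $\Theta$ of positive length is known to contain $f(x_0)$. We write $|\cdot|$ for the Euclidean norm, $\mathbb B(x,r)$ for a closed ball and $\mu$ for Lebesgue measure. Positive constants $c$ and $C$ may change from line to line, and do not depend on $n$ or on the scale $b$ used below.

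A *first-order shape restriction* is a nonempty compact subset $\mathcal V$ of a finite-dimensional space of $C^\infty$ vector fields
$$Z=v(x,t)\cdot\partial_x+\beta(x,t)\,\partial_t\qquad\text{on }\mathbb R^k\times\mathbb R .$$
We call $t$ the level. A *curve of $\mathcal V$* is an integral curve $(x(s),t(s))$, $0\le s\le T$, of a member of $\mathcal V$ along which $x(s)\in\mathcal D$. A function $f:\mathcal D\to\mathbb R$ *obeys* $\mathcal V$ if, along every such curve,
$$f(x(0))>t(0)\quad\Longrightarrow\quad f(x(T))\ge t(T).\tag{2.1}$$
This definition requires no smoothness. For $f\in C^1$, it is equivalent to (1.1) for all $Z\in\mathcal V$. Indeed, (1.1) gives $\frac{d}{ds}\{f(x)-t\}\ge-C|f(x)-t|$ along a curve, so a positive gap stays positive. Conversely, if (1.1) fails at an interior point, the curve through the graph at that point violates (2.1).

Let $\mathcal M$ be the set of Borel functions that obey $\mathcal V$ and have $f(x_0)\in\Theta$. For $\gamma\in(0,1]$, let $\Lambda(\gamma,C)$ be the set of functions with $|f(x)-f(x')|\le C|x-x'|^\gamma$ on $\mathcal D$. Let $\Lambda(0,C)$ be the set of *all* functions, and put $1/0=\infty$. For $0\le\gamma_2\le\gamma_1\le1$ with $\gamma_1>0$, and $C_1,C_2>0$, define
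$$\mathcal F_2=\mathcal M\cap\Lambda(\gamma_2,C_2),\qquad\mathcal F_1=\mathcal F_2\cap\Lambda(\gamma_1,C_1).$$
The following assumption is used only for lower bounds.

**Assumption 2.1.** There are $e\in\mathbb R^k$ and $\bar\beta\ge0$ such that $e\cdot v\ge1$ and $\beta\le\bar\beta$ on $\mathcal D\times\mathbb R$ for all $Z\in\mathcal V$. For $j=1,2$, the function $x\mapsto\bar\beta\,e\cdot x$ belongs to $\Lambda(\gamma_j,C_j')$ for some $C_j'<C_j$.

For a fixed closed convex cone, the existence of $e$ means that the cone contains no line. The second sentence holds automatically when $\beta\le0$.

## 3. Adaptive Confidence Intervals

### 3.1. Notion of Adaptivity

Fix $\alpha\in(0,1/2)$, and let
$$L_n^*=\inf_{CI}\ \sup_{f\in\mathcal F_1}\mathbf E_f\,\mu(CI),$$
where the infimum is over CIs with coverage at least $1-\alpha$ at every $f\in\mathcal F_2$. The order of $L_n^*$ is the minimax rate of adaptation. These probabilities and expectations average over the design. The CIs we construct have the stronger property of coverage conditional on every design.

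Our lower bounds use a standard two-point argument. Suppose a CI has coverage $1-\alpha$ under two distributions of the data whose total variation distance is at most $\tau$, and whose targets differ by $b$. Under either distribution, it contains both targets with probability at least $1-2\alpha-\tau$. Hence
$$\mathbf E\,\mu(CI)\ge(1-2\alpha-\tau)\,b.\tag{3.1}$$
For regression functions $f$ and $g$, Pinsker's inequality allows $\tau=\frac12(n\bar p)^{1/2}\|f-g\|_{L^2}$.

### 3.2. Choosing the Scale

The next lemma combines upper and lower bounds at many scales without a Bonferroni factor. The statistics need not be linear or independent.

**Lemma 3.1.** *Let $\mathcal B$ be a finite nonempty subset of $\{1,\frac12,\frac14,\dots\}$. For $b\in\mathcal B$, let $L_b$ and $U_b$ be statistics such that, for a known $\kappa$ and the target $\psi$,*
$$\mathbf EL_b-\kappa b\le\psi\le\mathbf EU_b+\kappa b.$$
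*Suppose that each of $L_b$ and $U_b$ deviates from its mean by more than $\lambda b$ with probability at most $2e^{-\lambda^2/\kappa^2}$, for all $\lambda>0$. Choose $K\ge2\kappa$ with $4\sum_{j\ge0}\exp\{-4^jK^2/(64\kappa^2)\}\le\alpha$. Let $\hat b$ attain*
$$\hat\rho=\min_{b\in\mathcal B}\max\{b,\,(U_b-L_b)/K\}.$$
*Then $CI=[L_{\hat b}-K\hat\rho,\ U_{\hat b}+K\hat\rho]$ covers $\psi$ with probability at least $1-\alpha$. With $\Delta_b=\mathbf E(U_b-L_b)$,*
$$\mathbf E\,\mu(CI)\le C(\alpha,\kappa)\min_{b\in\mathcal B}\{b+(\Delta_b)_+\}.$$

*Proof.* Let $\rho=\min_b\max\{b,\Delta_b/K\}$. Consider the event that $U_b$ and $L_b$ are within $K\rho/4$ of their means for all $b\le2\rho$. Listed in decreasing order from $j=0$, the $j$th such scale is at most $2^{1-j}\rho$. By the choice of $K$, the event has probability at least $1-\alpha$.

On this event, evaluating the criterion at the scale that attains $\rho$ gives $\hat b\le\hat\rho\le3\rho/2$. Evaluating it at $\hat b$ then gives $\rho\le\hat\rho+\rho/2$, so $\rho\le2\hat\rho$. Therefore
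$$\psi\le U_{\hat b}+K\rho/4+\kappa\hat b\le U_{\hat b}+K\hat\rho,$$
and the lower end is symmetric.

The length is at most $3K\hat\rho$. For every $b$, we have $\hat\rho\le b+(U_b-L_b)_+/K$ and $\mathbf E(U_b-L_b)_+\le(\Delta_b)_++C\kappa b$. ∎

## 4. Adaptive Inference for $f(x_0)$

### 4.1. Brackets and Reachable Sets

Let $Z_0=\partial_t$, and let $Z_1,\dots,Z_m\in\mathcal V$ be a basis of the linear span of $\mathcal V$. A *bracket* is a field
$$B=[Z_{j_1},[\dots,[Z_{j_{r-1}},Z_{j_r}]]],\qquad r\ge1.$$
Its weight $w(B)$ counts $1$ for each occurrence of $Z_0$ and $1/\gamma_1$ for each other field. For $i=1,\dots,k$, let $w_i(t)$ be the least $w$ such that the brackets of weight at most $w$ span at least $i+1$ dimensions at $(x_0,t)$. Set $w_i(t)=\infty$ if there is no such $w$. Define
$$Q(t)=\sum_{i=1}^k\min\{w_i(t),1/\gamma_2\},\qquad Q=\max_{t\in\Theta}Q(t).$$

When $\gamma_2>0$, we also use the coordinate fields $\partial_{x_i}$, with weight $1/\gamma_2$. We call these fields and $Z_0,\dots,Z_m$ the *generators*. Selecting fields in order of weight shows that $1+Q(t)$ is the least total weight of a basis at $(x_0,t)$ made of brackets and coordinate fields. A basis at one level is a basis at nearby levels. Hence $Q(\cdot)$ is upper semicontinuous, and the maximum is attained.

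A *forward chain* starts at $(x_0,\theta)$ and takes finitely many steps. Each step lowers the level by a positive amount and then follows a curve of $\mathcal V$, possibly for time zero. Let $h_b=(b/C_2)^{1/\gamma_2}$, with $h_b=0$ if $\gamma_2=0$. Let $A_b^+(\theta)$ be the set of points of $\mathcal D$ within distance $h_b$ of some $x$ such that a forward chain ends at $(x,t)$ with $t\ge\theta-b$.

A *backward chain* raises the level and follows the curves in reverse. We define $A_b^-(\theta)$ from the backward chains that end at a level $t\le\theta+b$. Both sets are $\sigma$-compact, and neither depends on $(\gamma_1,C_1)$. Applying (2.1) at each step, and then the Hölder bound, gives for $f\in\mathcal F_2$
$$\begin{aligned}f(x_0)\ge\theta&\ \Longrightarrow\ f\ge\theta-2b\ \text{ on }A_b^+(\theta),\\ f(x_0)\le\theta&\ \Longrightarrow\ f\le\theta+2b\ \text{ on }A_b^-(\theta).\end{aligned}\tag{4.1}$$

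The following two lemmas show that $Q$ measures how much of the design space is informative about $f(x_0)$.

**Lemma 4.1.** *If $Q<\infty$, then for all small $b$ and all $\theta\in\Theta$,*
$$\mu\big(A_b^\pm(\theta)\cap\mathbb B(x_0,Cb^{1/\gamma_1})\big)\ge c\,b^{Q}.$$

**Lemma 4.2.** *Let $\gamma_2>0$, $t^*\in\Theta$ and $M<\infty$. Consider the paths $\dot z=\sum_Ya_Y(s)Y(z)$ that start at $(x_0,t^*)$, where $Y$ ranges over the generators and $\int|a_Y|\le Mb^{w(Y)}$. For small $b$, their endpoints lie in a set of measure at most $Cb^{1+Q(t^*)}$.*

### 4.2. Minimax Rate of Adaptation

**Theorem 4.1.**

*(i) There is a CI, depending only on $(\mathcal V,\Theta,\gamma_2,C_2,\alpha)$, that has coverage at least $1-\alpha$ over $\mathcal F_2$ for every $n$ and conditional on every design. For every $(\gamma_1,C_1)$ with $Q<\infty$,*
$$\sup_{f\in\mathcal F_1}\mathbf E_f\,\mu(CI)\le Cn^{-1/(2+Q)}.$$

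*(ii) If Assumption 2.1 holds and $Q<\infty$, then $L_n^*\asymp n^{-1/(2+Q)}$.*

*(iii) If Assumption 2.1 holds and $Q=\infty$, then $n^\epsilon L_n^*\to\infty$ for every $\epsilon>0$. If, in addition, the fields are real analytic, then $L_n^*\ge(1-2\alpha)\mu(\Theta)$ for every $n$.*

The case $Q=\infty$ arises exactly when $\gamma_2=0$ and the brackets fail to span $\mathbb R^{k+1}$ at some $(x_0,t)$ with $t\in\Theta$. For analytic restrictions without a smoothness bound, there are thus only two possibilities. Either honest CIs shrink at a polynomial rate, or the data are of essentially no use.

The table gives four examples, all with $\beta=0$. Assumption 2.1 holds in each.

| Restriction | $w_1,\dots,w_k$ | $Q$ when $\gamma_2=0$ |
|---|---|---|
| Fixed cone containing no line, spanning $k_+$ dimensions | $1/\gamma_1$ for $i\le k_+$, then $\infty$ | $k/\gamma_1$ if $k_+=k$, otherwise $\infty$ |
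| $\partial_pf+f\,\partial_mf\le0$, $k=2$ | $1/\gamma_1,\ 1+1/\gamma_1$ | $1+2/\gamma_1$ |
| $\partial_1f\ge0$ and $\partial_2f+x_1\partial_3f\ge0$, $k=3$ | $1/\gamma_1,\ 1/\gamma_1,\ 2/\gamma_1$ | $4/\gamma_1$ |
| $\sum_{i=1}^kf^{\,i-1}\partial_if\ge0$ | $i-1+1/\gamma_1$ | $k/\gamma_1+k(k-1)/2$ |

In the second row, $Z=-\partial_p-t\,\partial_m$ and $[\partial_t,Z]=-\partial_m$. At $\gamma_1=1$, the rate is $n^{-1/5}$ for every $\gamma_2\le1/2$, so a smoothness bound in this range adds nothing to the Slutsky inequality. The last row shows that one inequality can suffice in any dimension.

**Remark 4.1.** Taking $\gamma_2=\gamma_1$ gives $Q=k/\gamma_1$, the rate available when the smoothness is known. For $\gamma_2<\gamma_1$, we have $Q=k/\gamma_1$ if and only if the vectors $v(x_0,t)$ span $\mathbb R^k$ for every $t\in\Theta$. Brackets can therefore remove the need for a smoothness bound, but at a polynomial cost.

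Part (i) is proved in Section 5. We now prove the lower bounds.

*Proof of the lower bounds in Theorem 4.1.* Write $\ell(x)=\bar\beta\,e\cdot(x-x_0)$, and suppose first that $\gamma_2>0$. Let $t^*$ attain $Q$. For small $b$, choose $[t_0,t_0+b]\subseteq\Theta$ containing $t^*$. Put $H=C_0b^{1/\gamma_1}$ and
$$f_0(x)=t_0+\ell(x)+b\min\{1,\ (e\cdot(x-x_0))_+/H\}.$$
By Assumption 2.1, $t-f_0(x)$ is nonincreasing along every curve of $\mathcal V$, so $f_0$ obeys $\mathcal V$. The last term has Hölder constant at most $(|e|/C_0)^{\gamma_j}$ for the exponent $\gamma_j$. Hence $f_0\in\mathcal F_1$ when $C_0$ is large.

Let $\mathcal R\subset\mathcal D\times\mathbb R$ consist of the points reached from $(x_0,t_0+b)$ by finitely many moves of three kinds:

- lowering the level;
- following a curve of $\mathcal V$;
- jumping from $(x,t)$ to $(x',\,t-C_2|x-x'|^{\gamma_2})$.

No move increases $t-\ell(x)$, and a jump of length $r$ decreases it by at least $(C_2-C_2')r^{\gamma_2}$. Define $\phi(x)=\sup\{t:(x,t)\in\mathcal R\}$. The first two kinds of move show that $\phi$ obeys $\mathcal V$, and the third that $\phi\in\Lambda(\gamma_2,C_2)$. Both properties are preserved by maxima. Thus $g=\max\{f_0,\phi\}$ satisfies
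$$g\in\mathcal F_2,\qquad g(x_0)-f_0(x_0)=b,\qquad0\le g-f_0\le b.$$

Suppose that $g(x)>f_0(x)$, so that $(x,t)\in\mathcal R$ for some $t>f_0(x)$. Since $t-\ell(x)\le t_0+b$, we must have $e\cdot(x-x_0)<H$. Since $t-\ell(x)>t_0$, the moves leading to $(x,t)$ decrease $t-\ell$ by less than $b$ in total. The lowering moves therefore sum to less than $b$, and the jump lengths satisfy $\sum r^{\gamma_2}\le Cb$. As $\gamma_2\le1$, this gives $\sum r\le Cb^{1/\gamma_2}$. Because $e\cdot v\ge1$, the total time spent on curves is at most $H+|e|\sum r\le Cb^{1/\gamma_1}$.

The members of $\mathcal V$ are combinations of $Z_1,\dots,Z_m$ with bounded coefficients. Adding vertical moves of size $O(b)$ at both ends, we see that every point of $\{g>f_0\}\times[t_0,t_0+b]$ is an endpoint of a path as in Lemma 4.2. Hence $\mu\{g>f_0\}\le Cb^Q$ and $\|g-f_0\|_{L^2}^2\le Cb^{2+Q}$. Taking $b$ to be a small multiple of $n^{-1/(2+Q)}$ in (3.1) gives the lower bound in (ii).

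Now let $\gamma_2=0$. Imposing an auxiliary exponent $\gamma_2'\in(0,\gamma_1]$, with a large constant, shrinks both parameter spaces and cannot increase $L_n^*$. As $\gamma_2'\downarrow0$, the corresponding value of $Q$ eventually equals the original one if that is finite, and tends to infinity otherwise. This completes the lower bound in (ii) and proves the first claim in (iii).

For the last claim, we use the theorem of Nagano (1966). It states that the orbit of a point under a family of real analytic vector fields is an immersed submanifold, whose dimension is the rank of the generated Lie algebra at that point. The orbit of $(x_0,t^*)$ under $\mathcal V\cup\{\partial_t\}$ is thus a null set when $Q(t^*)=\infty$. It is invariant under vertical shifts, so it equals $O\times\mathbb R$ with $\mu(O)=0$.

Take $f_0=\min\Theta+\ell\in\mathcal F_1$. Define $\phi$ as above, but starting from $(x_0,\max\Theta)$ and without jumps. Then $\phi$ is Borel, because $\mathcal R$ is $\sigma$-compact, and $\phi=-\infty$ outside $O$. So $g=\max\{f_0,\phi\}$ belongs to $\mathcal M$, equals $f_0$ almost everywhere, and has $g(x_0)=\max\Theta$. Apply (3.1) with $\tau=0$. ∎

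## 5. Construction of the Adaptive CI

For $b\in\{1,\frac12,\frac14,\dots\}$, let $\Theta_b$ consist of $\max\Theta$ and the points of $\Theta$ of the form $\min\Theta+jb$, with $j$ an integer. The CI is computed as follows.

1. Let $\mathcal B$ be the set of $b$ for which each set $A_b^\pm(\theta)$, $\theta\in\Theta_b$, contains at least $b^{-2}$ design points. If $\mathcal B$ is empty, report $\Theta$.
2. For $b\in\mathcal B$, let $\bar y_b^\pm(\theta)$ be the average response at the $b^{-2}$ design points of $A_b^\pm(\theta)$ that are nearest to $x_0$. Break ties by index.
3. Compute
$$U_b=\max_{\theta\in\Theta_b}\big\{\bar y_b^+(\theta)-|\bar y_b^+(\theta)-\theta|\big\},\qquad L_b=\min_{\theta\in\Theta_b}\big\{\bar y_b^-(\theta)+|\bar y_b^-(\theta)-\theta|\big\}.$$
4. Report the intersection of $\Theta$ with the CI of Lemma 3.1, using $\kappa=7$.

The observations that bound $f(x_0)$ depend on the value of $f(x_0)$ itself. Step 3 deals with this by trying every level $\theta$ and penalizing the levels that disagree with their own average.

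*Proof of Theorem 4.1(i).* Condition on the design. Each average is normal with standard deviation $b$, and $U_b$ and $L_b$ are $2b$-Lipschitz functions of the error vector. By Gaussian concentration, each deviates from its mean by more than $\lambda b$ with probability at most $2e^{-\lambda^2/8}$.

Let $f\in\mathcal F_2$, and let $\theta$ be the largest point of $\Theta_b$ not exceeding $f(x_0)$. By (4.1), $\mathbf E\bar y_b^+(\theta)\ge\theta-2b$. The term of $U_b$ at $\theta$ equals $\theta-2(\theta-\bar y_b^+(\theta))_+$, so
$$\mathbf EU_b\ge\theta-6b\ge f(x_0)-7b.$$
Similarly, $\mathbf EL_b\le f(x_0)+7b$. Lemma 3.1 now gives the coverage.

Next let $f\in\mathcal F_1$. With the constants of Lemma 4.1, let $b$ be the smallest dyadic scale such that $n\underline p\,c\,b^Q\ge2b^{-2}$. Then $b\asymp n^{-1/(2+Q)}$. By Chernoff's inequality, all the sets $A_b^\pm(\theta)\cap\mathbb B(x_0,Cb^{1/\gamma_1})$, $\theta\in\Theta_b$, contain at least $b^{-2}$ design points, except with probability at most $Cb^{-1}e^{-b^{-2}/4}\le Cb$. The exceptional designs contribute $O(b)$ to the expected length.

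On the other designs, $b\in\mathcal B$, and $|f(x_i)-f(x_0)|\le Cb$ at every point used at this scale. Thus $|\bar y_b^+(\theta)-f(x_0)|\le Cb+b|N_\theta|$ with $N_\theta$ standard normal. It follows that
$$U_b-f(x_0)\le Cb+\sum_{\theta\in\Theta_b}\big(2b|N_\theta|-|\theta-f(x_0)|\big)_+ .$$
The sum has expectation $O(b)$, since the grid has spacing $b$ apart from its last point. The same argument applies to $L_b$. Hence $\Delta_b\le Cb$, and Lemma 3.1 gives the length. ∎

## 6. Demand with Unobserved Heterogeneity

We now replace the additive error by differences in preferences. There are $k=d+1\ge2$ goods, the last of which has price one. A budget is $x=(p,m)\in\mathcal D\subset(0,\infty)^k$, where $p$ lists the other $d$ prices and $m$ is income. A demand function is a Borel map $q:\mathcal D\to[0,\infty)^d$ with $p\cdot q(x)\le m$, and the remaining income is spent on the last good. All demand functions take values in a fixed cube $[0,M]^d$.

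We use the weakest form of the weak axiom: there are no two budgets at each of which the bundle chosen at the other costs strictly less than income. For budgets $x$ and $x+(\delta,\eta)$, this says that
$$\delta\cdot q\big(x+(\delta,\eta)\big)>\eta\quad\Longrightarrow\quad\delta\cdot q(x)\ge\eta.\tag{6.1}$$
It holds whenever $q$ maximizes a locally nonsatiated utility function.

A *population* is a jointly measurable map $q(x,\xi)$, together with a distribution of the type $\xi$, such that every $q(\cdot,\xi)$ is a demand function satisfying (6.1). The space of types is arbitrary. We observe $x_i$ and $y_i=q(x_i,\xi_i)$, where the types are i.i.d. and independent of the design. For a given $C^\infty$ function $\varphi$ on $\mathbb R^d$, the target is
$$\psi(x_0)=\mathbf E\,\varphi\big(q(x_0,\xi)\big).$$
Mean demand for the first good corresponds to $\varphi(\theta)=\theta_1$.

For $\gamma\in(0,1]$, let $\mathcal P(\gamma,C_1)$ be the set of populations with $|q(x,\xi)-q(x_0,\xi)|\le G(\xi)|x-x_0|^\gamma$ for all $x$, for some $G$ with $\mathbf EG\le C_1$. Let $\Theta^\circ$ be the set of $\theta\in(0,\infty)^d$ with $p\cdot\theta<m$ at every budget. Let $\mathcal D_0$ be a compact set of positive measure in the interior of $\mathcal D$.

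**Theorem 6.1.** *For each interior $x_0$, there is a CI for $\psi(x_0)$ that has coverage at least $1-\alpha$ for every population, for every $n$ and conditional on every design. These CIs have the following properties.*

*(i) For every $\gamma\in(0,1]$ and $C_1>0$,*
$$\sup_{\mathcal P(\gamma,C_1)}\mathbf E\,\mu(CI(x_0))\le Cn^{-1/(2+k/\gamma)}.$$

*(ii) Uniformly over all populations,*
$$\int_{\mathcal D_0}\mathbf E\,\mu(CI(x_0))\,dx_0\le Cn^{-1/(2+k)}.$$

*(iii) If $\varphi$ is not constant on $\Theta^\circ$, no CIs with coverage over all populations improve on either rate. The rate in (i) cannot be improved even if coverage is required only for the populations of utility maximizers in $\mathcal P(\gamma,C_1)$.*

The construction uses one bit from each household: whether its bundle would have cost strictly less than income at the target budget. Write $x_i-x_0=(\delta_i,\eta_i)$, so that this bit is $1\{\delta_i\cdot y_i>\eta_i\}$.

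For dyadic $b\in[1/n,1]$, put $H_b=(nb^2)^{-1/k}$. Consider weights that vanish unless $x_i\in\mathbb B(x_0,H_b)$ and satisfy
$$0\le a_i\le C_*b^2,\qquad\sum_{i=1}^na_i\le C_*.\tag{6.2}$$
Choose such weights, and an intercept $a_0$, to minimize
$$\epsilon_b=\sup_{\theta\in[0,M]^d}\Big|a_0+\sum_{i=1}^na_i1\{\delta_i\cdot\theta\ge\eta_i\}-\varphi(\theta)\Big|.$$
The indicators take finitely many values, so this is a finite linear program. It involves only the design, and we fix a measurable solution. Define
$$L_b=a_0-\epsilon_b+\sum_{i=1}^na_i1\{\delta_i\cdot y_i>\eta_i\}.$$
Let $-U_b$ be the same statistic computed for $-\varphi$. We report the CI of Lemma 3.1 with $\kappa=C_*$, intersected with $\varphi([0,M]^d)$. Coverage holds for any $C_*>0$. The length bounds require $C_*$ to exceed a constant that depends only on $\varphi$, $\mathcal D$ and $\underline p$.

For two goods, the rate in (i) is faster than the Slutsky rate in Section 4. With additive errors, only a thin sector of budgets bounds $f(x_0)$. Here the recorded choices are themselves rational, and every nearby budget yields a valid inequality.

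---

# Supplement

## S1. Proofs of Lemmas 4.1 and 4.2

### S1.1. Proof of Lemma 4.1

We treat $A_b^+$, and take $Z_0=-\partial_t$ in this proof, which changes the brackets only by signs. For $A_b^-$, reverse the sign of every field.

Fix $t^*\in\Theta$. Choose a basis $B_1,\dots,B_{k+1}$ at $(x_0,t^*)$ of total weight $1+Q(t^*)$, made of brackets followed by any coordinate fields. Its determinant is bounded away from zero at $z=(x_0,\theta)$ for $\theta$ near $t^*$. By compactness of $\Theta$, it suffices to prove the bound uniformly for such $\theta$.

**Step 1: A family of chains.** To the bracket $[Z_{j_1},[\dots,[Z_{j_{r-1}},Z_{j_r}]]]$, attach the block
$$Z_{j_1},\dots,Z_{j_{r-1}},Z_{j_r},Z_{j_{r-1}},\dots,Z_{j_1},$$
and call $Z_{j_r}$ its center. A coordinate field forms a block by itself and is its center. Concatenate the $k+1$ blocks, and insert an extra $Z_0$ before every $Z_j$ with $j\ge1$. Call the resulting sequence $Y_1,\dots,Y_N$. For a small fixed $\epsilon>0$, define
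$$\Psi(s)=\exp\big(\epsilon b^{w(Y_N)}s_NY_N\big)\circ\dots\circ\exp\big(\epsilon b^{w(Y_1)}s_1Y_1\big)(z),\qquad s\in[-1,1]^N,$$
where $\exp$ denotes the flow.

For $s\in[\frac12,1]^N$, this is a forward chain followed by a displacement of length at most $h_b$. All weights are at least one, so the level changes by at most $b$. Hence
$$\Psi\big([\tfrac12,1]^N\big)\subseteq\big(A_b^+(\theta)\cap\mathbb B(x_0,Cb^{1/\gamma_1})\big)\times[\theta-b,\theta+b].$$
It suffices to show that this image contains a set of measure at least $cb^{1+Q}$.

**Step 2: A large Jacobian.** Let $J(s)$ be the Jacobian determinant of $\Psi$ in the $k+1$ variables attached to the centers. Give the inserted fields time zero, and give each block the times
$$\sigma_1,\dots,\sigma_{r-1},\,0,\,-\sigma_{r-1},\dots,-\sigma_1.$$
Every block then acts as the identity map. The derivative of the composition in the central time of a block is the pullback
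$$V(\sigma)=\exp(\sigma_1Z_{j_1})^*\cdots\exp(\sigma_{r-1}Z_{j_{r-1}})^*Z_{j_r},$$
evaluated at $z$. Its mixed derivative $\partial_{\sigma_1}\cdots\partial_{\sigma_{r-1}}V(0)$ is the bracket attached to the block.

Let $F$ be the determinant of these $k+1$ vectors, as a function of all the variables $\sigma$. Different columns involve different variables. The mixed first derivative of $F$ in all of them therefore equals $\det(B_1,\dots,B_{k+1})(z)$ at zero.

Integrate this derivative over the box in which each $\sigma$ ranges from $0$ to $\epsilon b^{w}$, where $w$ is the weight of its field. The integral is an alternating sum of the values of $F$ at the corners. So, for small $b$, at some corner $|F|$ is at least a constant times the volume of the box. The central variables contribute their own factors $\epsilon b^w$ to $J$, and we obtain
$$\sup_{[-1,1]^N}|J|\ge cb^{1+Q(t^*)}\ge cb^{1+Q}.$$

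**Step 3: From the Jacobian to the volume.** Let $P$ be the Taylor polynomial of $\Psi$ at zero, of a fixed degree $T\ge2Q+2$. On the cube, $\|\Psi-P\|_{C^1}\le Cb^{T+1}$ and $\|P\|_{C^2}\le C$. The corresponding Jacobian $J_P$ is a polynomial of bounded degree, and its supremum on $[-1,1]^N$ is at least $cb^{1+Q}$.

All norms on polynomials of bounded degree are equivalent. In particular, the supremum on $[\frac12,1]^N$ controls the $C^1$ norm on $[-1,1]^N$. Hence $|J_P|\ge cb^{1+Q}$ on a ball of radius $c$ inside $[\frac12,1]^N$. Fix the noncentral variables at the center of this ball. This leaves a $(k+1)$-dimensional ball $S$. Let $S'$ be the concentric ball of half the radius.

For $s\in S'$, we have $\|DP(s)^{-1}\|\le Cb^{-1-Q}$. Consider the map
$$s'\mapsto s'-DP(s)^{-1}\{\Psi(s')-P(s)\}.$$
It sends $\mathbb B(s,r)$ into the ball around $s$ of radius $Cb^{-1-Q}(r^2+b^{T+1})$. This radius is at most $r$ when $r$ is a small multiple of $b^{1+Q}$ and $b$ is small. By Brouwer's theorem, the map has a fixed point, so $P(S')\subseteq\Psi(S)$.

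By Bézout's theorem, a point has at most $T^{k+1}$ preimages under $P$ at which $J_P\ne0$. The area formula gives
$$\mu(P(S'))\ge T^{-(k+1)}\int_{S'}|J_P|\ge cb^{1+Q}.\qquad∎$$

### S1.2. Proof of Lemma 4.2

Write $z^*=(x_0,t^*)$. Let $\mathcal L_w$ be the real linear span of the iterated brackets of generators of weight at most $w$. By the Jacobi identity, $[\mathcal L_w,\mathcal L_{w'}]\subseteq\mathcal L_{w+w'}$.

Choose such brackets $B_1,\dots,B_{k+1}$, with weights $\omega_i$, so that for every $w$ the vectors $B_i(z^*)$ with $\omega_i\le w$ form a basis of $\mathcal L_w(z^*)$. Any bracket containing a coordinate field has weight at least $1/\gamma_2$, and $\mathcal L_{1/\gamma_2}(z^*)=\mathbb R^{k+1}$. Therefore $\sum_i\omega_i=1+Q(t^*)$. For a multi-index $I$, write $B^I=B_1^{I_1}\cdots B_{k+1}^{I_{k+1}}$ for the differential operator.

**Step 1: Ordering products.** Let $Y_l\in\mathcal L_{v_l}$ for $l=1,\dots,r$, where the $v_l$ are real numbers. We claim that $F\mapsto Y_1\cdots Y_rF(z^*)$ is a linear combination of the functionals $F\mapsto B^IF(z^*)$ with $\sum_iI_i\omega_i\le\sum_lv_l$.

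We use induction on $r$. Each $Y_l$ is a combination of the $B_i$ with $\omega_i\le v_l$, plus a member of $\mathcal L_{v_l}$ that vanishes at $z^*$. By linearity, we may assume that every factor is of one of these two kinds. Exchanging adjacent factors changes the product by a shorter product with the same bound on its total weight, to which the induction hypothesis applies. If some factor vanishes at $z^*$, move it to the far left, which makes the product zero at $z^*$. Otherwise, sort the factors. This proves the claim.

**Step 2: Coordinates.** The map
$$\Xi(\zeta)=\exp(\zeta_{k+1}B_{k+1})\circ\dots\circ\exp(\zeta_1B_1)(z^*)$$
is a diffeomorphism near zero, and $\partial^I(F\circ\Xi)(0)=B^IF(z^*)$. Let $F_i$ be the $i$th component of $\Xi^{-1}$. Then $B^IF_i(z^*)=0$ unless $B^I=B_i$. By Step 1, every product of generators of total weight less than $\omega_i$ annihilates $F_i$ at $z^*$.

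**Step 3: Expansion along a path.** A path as in the lemma stays within $O(b)$ of $z^*$. For smooth $F$,
$$F(z(s))=F(z^*)+\sum_Y\int_0^sa_Y(s')\,YF(z(s'))\,ds'.$$
Start with $F_i$, and iterate this identity $T\ge\omega_i$ times. The remainder is $O(b^T)$. Every other term is a constant $Y_1\cdots Y_rF_i(z^*)$ times an iterated integral of size $O(b^{w(Y_1)+\dots+w(Y_r)})$. By Step 2, the constant vanishes unless this exponent is at least $\omega_i$.

Thus $|F_i|\le Cb^{\omega_i}$ at the endpoint. The endpoints lie in the image under $\Xi$ of a box of volume $Cb^{\sum_i\omega_i}$. ∎

## S2. Proof of Theorem 6.1

**Step 1: Coverage.** Condition on the design. By (6.1),
$$1\{\delta_i\cdot y_i>\eta_i\}\le1\{\delta_i\cdot q(x_0,\xi_i)\ge\eta_i\}.$$
The definition of $\epsilon_b$ then gives $\mathbf EL_b\le\psi(x_0)$, and likewise $\mathbf EU_b\ge\psi(x_0)$. By (6.2), $\sum_ia_i^2\le C_*^2b^2$. Hoeffding's inequality gives the tail bound in Lemma 3.1, and coverage follows.

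**Step 2: Good weights exist.** We represent $\varphi$ as a mixture of indicators of half-spaces, as in Barron (1993). Multiply $\varphi$ by a smooth cutoff equal to one on $[0,M]^d$. Fourier inversion in polar coordinates gives
$$\varphi(\theta)=\int h_\nu(\nu\cdot\theta)\,d\nu,\qquad h_\nu(s)=\operatorname{Re}\int_0^\infty\hat\varphi(r\nu)e^{irs}r^{d-1}dr.$$
Here $\nu$ ranges over the unit sphere of $\mathbb R^d$, with counting measure if $d=1$, and $\hat\varphi$ is the suitably normalized Fourier transform. The derivatives $h_\nu'$ are uniformly bounded.

With $S=M\sqrt d$, we obtain on the cube
$$\varphi(\theta)=\text{const}+\int\!\!\int_{-S}^{S}a(\nu,s)\,1\{\nu\cdot\theta\ge s\}\,ds\,d\nu,$$
where $a(\nu,s)=h_\nu'(s)$. Adding a constant to $a$ changes the double integral by a constant, since $\int\nu\,d\nu=0$. We may therefore take $0\le a\le C$.

Write $H=H_b$, and suppose that $\mathbb B(x_0,H)\subseteq\mathcal D$. Average the last display over $r\in[H/(2+2S),\,H/(1+S)]$, and substitute $(\delta,\eta)=r(\nu,s)$, whose Jacobian is $r^d$. This gives
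$$\varphi(\theta)=\text{const}+\int W(\delta,\eta)\,1\{\delta\cdot\theta\ge\eta\}\,d\delta\,d\eta,$$
where $0\le W\le CH^{-k}$ and $W$ is supported in $\mathbb B(0,H)$.

Consider the weights $a_i=W(x_i-x_0)/\{np_X(x_i)\}$. They are at most $Cb^2$, and their sum has bounded mean and variance at most $Cb^2$. For large $C_*$, they satisfy (6.2) except with probability $O(b^2)$.

We next use a maximal inequality (van der Vaart and Wellner, 1996, Theorem 2.14.1). For a VC class of functions with envelope $F$, the expected supremum of the centered sample mean is at most $Cn^{-1/2}(\mathbf EF^2)^{1/2}$, where $C$ depends only on the VC index. Our functions are indicators of half-spaces multiplied by $F=W/p_X$, and $\mathbf EF^2\le CH^{-k}$. The expected uniform error of these weights is thus at most $C(nH^k)^{-1/2}=Cb$. When they violate (6.2), zero weights give a bounded error. Hence $\mathbf E\epsilon_b\le Cb$.

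**Step 3: Length.** Define
$$R(x_0,\delta,\eta)=\mathbf P\big\{\delta\cdot q(x_0+(\delta,\eta),\xi)\le\eta\le\delta\cdot q(x_0,\xi)\big\}.$$
Conditional on the design,
$$\psi(x_0)-\mathbf EL_b\le2\epsilon_b+\sum_ia_iR(x_0,\delta_i,\eta_i).$$
The analogous bound holds for $U_b$. Now use $a_i\le C_*b^2$ and $nb^2=H^{-k}$, and average over the design. Lemma 3.1 and Step 2 give
$$\mathbf E\,\mu(CI(x_0))\le Cb+CH^{-k}\int_{\mathbb B(0,H)}R(x_0,\delta,\eta)\,d\delta\,d\eta.\tag{S.1}$$

For a population in $\mathcal P(\gamma,C_1)$, fix $\xi$ and $\delta$. The event in $R$ confines $\eta$ to an interval of length $G(\xi)H^{1+\gamma}$. So (S.1) is at most $C(b+H^\gamma)$. Taking $b\asymp n^{-1/(2+k/\gamma)}$ proves (i).

For (ii), integrate (S.1) over $x_0\in\mathcal D_0$. The two equalities in the event defining $R$ hold on null sets of $(x_0,\delta,\eta)$. For the first one, this follows by using $x_0+(\delta,\eta)$ as a variable in place of $x_0$. Fix $\xi$ and $(\delta,\eta)$ with $\delta\ne0$, and consider the set
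$$\big\{x\in\mathcal D_0:\ \delta\cdot q(x+(\delta,\eta),\xi)<\eta<\delta\cdot q(x,\xi)\big\}.$$

This set cannot contain both $x$ and $x+r(\delta,\eta)$ with $r>1$. Otherwise, the budgets $x+(\delta,\eta)$ and $x+r(\delta,\eta)$ would violate (6.1). So it meets each line parallel to $(\delta,\eta)$ in a set of length at most $H$, and has measure at most $CH$. The integral of (S.1) is therefore at most $C(b+H)$. Taking $b\asymp n^{-1/(2+k)}$ proves (ii).

**Step 4: Two populations.** Since $\varphi$ is not constant on the open convex set $\Theta^\circ$, we may assume that $\partial_1\varphi$ is bounded away from zero on a small ball inside $\Theta^\circ$. Let $\xi\in\mathbb R^d$ have density $\varrho^2$, where $\varrho$ is smooth and supported in the concentric ball of half the radius.

Write $x_0=(p_0,m_0)$, $\delta=p-p_0$ and $b=H^\gamma$, where $H$ is now a small free parameter. Let $\chi$ be a smooth function supported in the unit ball of $\mathbb R^{d+1}$. Require that $\chi(0)=0$ and that its gradient in the first $d$ variables, $\nabla'\chi$, equals $(1,0,\dots,0)$ at zero. Define the expenditure functions
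$$\mathcal E_0(p,u)=u+\xi\cdot\delta-\frac{\lambda|\delta|^{1+\gamma}}{1+\gamma},\qquad\mathcal E_1(p,u)=\mathcal E_0(p,u)+\epsilon bH\,\chi\Big(\frac\delta H,\frac{u-m_0}H\Big),$$
where $\lambda>0$ is small and $\epsilon>0$ is small relative to $\lambda\gamma$.

On $0<|\delta|\le H$, the Hessian of $\mathcal E_0$ in $p$ is at most $-\lambda\gamma b/H$ times the identity. The Hessian of the perturbation has norm at most $C\epsilon b/H$. So both functions are $C^1$ and concave in $p$. Also, $\partial_u\mathcal E_j\in[\frac12,\frac32]$.

Define $V_j$ by $\mathcal E_j(p,V_j(p,m))=m$, and let $q_j(x,\xi)=\nabla_p\mathcal E_j(p,V_j(x))$. Explicitly,
$$q_0=\xi-\lambda|\delta|^{\gamma-1}\delta,\qquad q_1=q_0+\epsilon b\,\nabla'\chi\Big(\frac\delta H,\frac{V_1-m_0}H\Big).$$
Both take values in $\Theta^\circ$. The perturbation is bounded by $C\epsilon b$ and has Lipschitz constant at most $C\epsilon b/H$ in $x$. Hence both populations belong to $\mathcal P(\gamma,C_1)$ for small $\lambda$ and $\epsilon$.

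These demands maximize the continuous and strictly increasing utility function
$$(z,z_k)\mapsto\min_{p'}V_j(p',\,p'\cdot z+z_k),$$
where $p'$ ranges over the prices in $\mathcal D$. Indeed, taking $p'=p$ shows that every bundle affordable at $x$ has utility at most $V_j(x)$. At prices $p'$, the bundle chosen at $x$ costs $m+(p'-p)\cdot q_j(x)$. By concavity, this is at least $\mathcal E_j(p',V_j(x))$, so the chosen bundle has utility $V_j(x)$.

**Step 5: Lower bounds.** At $x_0$, we have $V_1=m_0$, $q_0=\xi$ and $q_1=\xi+\epsilon b(1,0,\dots,0)$. The two targets thus differ by at least $cb$.

Fix $x$, and write $h(\xi)=q_1(x,\xi)-q_0(x,\xi)$. This vanishes on the support of $\xi$ unless $|x-x_0|\le CH$. Implicit differentiation gives $|\nabla_\xi V_1|\le2|\delta|$, so $\|h\|_{C^1}\le Cb$. For small $b$, the map $T(\xi)=\xi+h(\xi)$ is a diffeomorphism. The squared Hellinger distance between the two conditional distributions of $y_i$ is then
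$$\int\Big\{\varrho(\xi)-\varrho(T\xi)\sqrt{\det DT(\xi)}\Big\}^2d\xi\le Cb^2.$$
For the whole sample, the squared Hellinger distance is at most $Cnb^2H^k=Cnb^{2+k/\gamma}$. Taking $b$ to be a small multiple of $n^{-1/(2+k/\gamma)}$ in (3.1) shows that the rate in (i) cannot be improved.

Finally, take $\gamma=1$, so that $q_0=\xi-\lambda(p-p_0)$. This population has the same form around every point of $\mathcal D_0$, after a shift of $\xi$ of size $O(\lambda)$. The argument above therefore gives expected length at least $cn^{-1/(2+k)}$ under this one population, uniformly over target budgets in $\mathcal D_0$. Integrating shows that the rate in (ii) cannot be improved. ∎
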